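\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[The Hasse principle for fibre products]{The Hasse principle for fibre products of pencils of plane cubics}
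\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a cubic field, and consider the pencil of plane cubics $\Tr_{K/\Q}(x)^3=u\,\N_{K/\Q}(x)$. Fibre products of such pencils give rise to Calabi--Yau threefolds and to smooth cubic threefolds. Under a condition at the prime $3$, we prove the Hasse principle for these varieties, assuming neither Schinzel's hypothesis nor the finiteness of Tate--Shafarevich groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ and $K'$ be cubic number fields, and let $g\in\mathrm{PGL}_2(\Q)$ be such that none of $g(0)$, $g(27)$, $g(\infty)$ belongs to $\{0,27,\infty\}$. Consider the equations
$$\Tr_{K/\Q}(x)^3=t\,\N_{K/\Q}(x),\qquad \Tr_{K'/\Q}(y)^3=g(t)\,\N_{K'/\Q}(y)$$
in $\PP(K)\times\PP(K')\times\PP^1$. Each of them defines a pencil of plane cubics having no section over $\Q$. Together they define a variety with a smooth projective model $X$ that is a simply connected Calabi--Yau threefold, of the type introduced by Schoen \cite{Sch}.

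It is an open question whether the Brauer--Manin obstruction is the only obstruction to the Hasse principle for Calabi--Yau threefolds. Our purpose is to answer it for the threefolds $X$. We work with any number of pencils (see Theorem \ref{main}); for two pencils the outcome is as follows (see Corollary \ref{unconditional}).

\medskip\noindent
{\bf Theorem.} {\it Suppose that the discriminants of $K$ and $K'$ are congruent to $2$ modulo $3$, and that $g$ maps some $3$-adic unit to a $3$-adic unit. If $X$ has a point over every completion of $\Q$, then $X(\Q)$ is Zariski dense in $X$.}

\medskip
The conditions at $3$ allow us to apply the $3$-converse theorem of Castella, Grossi, Lee and Skinner \cite{CGLS}. A converse theorem for all elliptic curves over $\Q$ has been announced in the preprint \cite{OAa}. We keep it as a hypothesis in the next statement (see Corollary \ref{conditional}).

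\medskip\noindent
{\bf Theorem.} {\it Suppose that the $3$-converse holds for all elliptic curves over $\Q$. Then, for all $K$, $K'$ and $g$ as above, the Brauer--Manin obstruction is the only obstruction to the Hasse principle for $X$. The Hasse principle itself holds unless $K$ and $K'$ are isomorphic cyclic fields.}

\medskip
In the excluded case the Hasse principle can fail (Example \ref{counterexample}). The method also applies to certain smooth cubic threefolds, for which the Hasse principle is predicted by a conjecture of Colliot-Th\'el\`ene \cite{CT} (see Theorem \ref{cubic}).

\medskip\noindent
{\bf Theorem.} {\it Suppose that the discriminants of $K$ and $K'$ are congruent to $2$ modulo $3$. Let $\alpha,\beta,\gamma$ be integers such that $3\nmid\alpha\beta$ and $27\gamma\notin\{0,\alpha,\beta,\alpha+\beta\}$. Then the Hasse principle holds for the smooth cubic threefold}
$$\alpha\,\N_{K/\Q}(x)+\beta\,\N_{K'/\Q}(y)=\gamma w^3,\qquad \Tr_{K/\Q}(x)=\Tr_{K'/\Q}(y)=w.$$

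\medskip
The first and third theorems rest on published results only. We know of no earlier result of this kind for Calabi--Yau threefolds. For arbitrary Calabi--Yau threefolds, and for arbitrary cubic threefolds, the questions remain open.

The idea of looking for a locally soluble fibre with a small Selmer group is due to Swinnerton-Dyer. It is developed in \cite{CSS} and \cite{Wi} under Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Under the second assumption alone, it is applied to diagonal cubic surfaces and threefolds in \cite{SD}, and to Kummer varieties in \cite{SS} and \cite{HS}. The theorem of Green, Tao and Ziegler replaces Schinzel's hypothesis in \cite{HSW}, and is combined with descent in \cite{KP} and \cite{Zy}. A converse theorem is used to pass from descent to rational points in \cite{OAb}. We modify Selmer groups one prime at a time as in \cite{MR10}. We also use the silent primes of \cite{MR18}, which were applied to isogeny descent in \cite{ABHS}.

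Sections \ref{notation} and \ref{cubics} collect the results that we quote and the local properties of the pencils. In \S\ref{selmer} we show how to prescribe the Selmer groups of a $3$-isogeny. The fibre products and the relevant Brauer classes are introduced in \S\ref{products}, and the main theorem is proved in \S\ref{hasse}. Cubic threefolds are the subject of \S\ref{application}.

\section{Definitions and notation}\label{notation}

{\bf Characters and cubic fields}

\medskip
We write $\omega$ for the quadratic character of $\Q(\sqrt{-3})$, and $\Fr_p$ for a Frobenius element at a prime $p$. If $\theta:\Gal(\overline\Q/\Q)\to\Q/\Z$ is a character and $a$ is a nonzero element of a field of characteristic $0$, then $(\theta,a)$ is the Brauer class of the associated cyclic algebra. Local invariants are normalized so that $\inv_p(\theta,a)=v_p(a)\theta(\Fr_p)$ when $\theta$ is unramified at $p$. Elements of $H^1(\Q,\Z/3\Z)$ are regarded as characters.

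A cubic field of discriminant $d$ is {\it cyclic} if $d$ is a square, and {\it pure} if $-3d$ is a square. Otherwise we call it {\it generic}.

\medskip
{\bf Selmer structures}

\medskip
Let $\chi$ be a Galois character with values in $\{\pm1\}$, possibly trivial, and let $M$ be the group $\Z/3\Z$ with Galois action given by $\chi$. The action on $M^*=\mathrm{Hom}(M,\mu_3)$ is given by $\chi\omega$. Note that $H^1(\R,M)=0$. All dimensions are taken over $\Z/3\Z$.

A {\it Selmer structure} on $M$ is a family $W$ of subgroups $W_p\subset H^1(\Q_p,M)$, indexed by the primes, such that $W_p$ is the unramified subgroup $H^1_{\nr}(\Q_p,M)$ for almost all $p$. Let $W_p^\perp\subset H^1(\Q_p,M^*)$ be the annihilator of $W_p$ under local duality. Set
\begin{align*}
\Sel(W)&=\{\xi\in H^1(\Q,M)\mid \xi_p\in W_p\text{ for all }p\},\\
\Sel^*(W)&=\{\eta\in H^1(\Q,M^*)\mid \eta_p\in W_p^\perp\text{ for all }p\}.
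\end{align*}
These groups are finite. If $p\neq3$ and $\chi$ is unramified at $p$, then the annihilator of $H^1_{\nr}(\Q_p,M)$ is $H^1_{\nr}(\Q_p,M^*)$.

Set $\delta(W)=\dim\Sel(W)-\dim\Sel^*(W)$. By the formula of Greenberg and Wiles (\cite{NSW}, Theorem 8.7.9), any two Selmer structures on $M$ satisfy
\begin{equation}\label{GW}
\delta(W')-\delta(W)=\sum_p(\dim W'_p-\dim W_p).
\end{equation}

\medskip
{\bf The $3$-converse}

\medskip
We say that {\it the $3$-converse holds} for an elliptic curve $E$ over $\Q$ if the following implication is true: if $\Sel_{3^\infty}(E/\Q)$ has $\Z_3$-corank one, then $E(\Q)$ has rank one.

\begin{theo}\label{converse}
Let $E$ be an elliptic curve over $\Q$ with good reduction at $3$. Suppose that $E$ has a Galois stable subgroup of order $3$ whose character, restricted to a decomposition group at $3$, is neither trivial nor equal to $\omega$. Then the $3$-converse holds for $E$.
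\end{theo}

\begin{proof}
This is the case $p=3$, $r=1$ of \cite{CGLS}, Theorem E.
\end{proof}

{\bf Prime values of linear polynomials}

\begin{theo}\label{GTZ}
Let $\psi_1,\dots,\psi_m\in\Z[Y_1,Y_2]$ be polynomials of degree one whose linear parts are pairwise non-proportional. Suppose that no prime divides all the values of $\psi_1\cdots\psi_m$ on $\Z^2$. Let $\Omega\subset\R^2$ be a nonempty open convex cone on which the linear parts are positive. Then there are infinitely many points of $\Omega\cap\Z^2$ at which all the $\psi_j$ take prime values.
\end{theo}

\begin{proof}
This is \cite{GT10}, Corollary 1.9. The two conjectures assumed there are proved in \cite{GT12} and \cite{GTZ}.
\end{proof}

\section{Cubic algebras and plane cubics}\label{cubics}

Let $k$ be a field, let $B$ be an \'etale $k$-algebra of rank $3$, and let $u\in k^\times$. We denote by $C(B,u)$ the curve in the projective plane $\PP(B)$ given by
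$$\Tr(x)^3=u\,\N(x).$$

\begin{lemma}\label{smooth}
{\rm (1)} If $u\neq27$, then $C(B,u)$ is smooth. If $u=27$, its only singular point is $x=1$.

{\rm (2)} Suppose that $\mathrm{char}(k)\neq2,3$, and that $k$ is infinite or $B$ is a field. Then $C(B,27)$ has a smooth $k$-point.
\end{lemma}

\begin{proof}
Over an algebraic closure the equation reads $s^3=ux_1x_2x_3$, where $s=x_1+x_2+x_3$. At a singular point, $3s^2=ux_jx_l$ for all $j\neq l$. If $3s^2=0$, then only one coordinate is nonzero, and such a point is not on the curve. Hence the coordinates are nonzero and equal, and $u=27$. This proves (1).

The trace form is nondegenerate on the plane $\Tr=0$. Under the hypotheses of (2), this plane therefore contains an element $y$ with $\Tr(y^2)\N(y)\neq0$. We have $\Tr(1+\lambda y)=3$ and
$$\N(1+\lambda y)=1-\tfrac12\lambda^2\Tr(y^2)+\lambda^3\N(y).$$
Taking $\lambda=\Tr(y^2)/(2\N(y))$, we obtain a point of $C(B,27)$ other than $1$.
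\end{proof}

{\bf The Jacobian}

\medskip
Suppose now that $\mathrm{char}(k)=0$ and $u\neq0,27$. Let $E_u$ be the curve $C(k^3,u)$ with origin $(1:-1:0)$. The substitution $(x_1:x_2:x_3)=(-y:x+y+u^{-1}:-u^{-1})$ gives the Weierstrass equation
\begin{equation}\label{weierstrass}
y^2+xy+u^{-1}y=x^3,\qquad \Delta=(u-27)/u^4.
\end{equation}

The group $S_3$ acts on $E_u$ by permuting the coordinates. The fixed points of a $3$-cycle in the plane are the points $(1:\zeta:\zeta^2)$ with $\zeta^3=1$, and none of them lies on $E_u$. The $3$-cycles are therefore translations. They move the origin to the two other points of trace zero, which are $(0,0)$ and $(0,-u^{-1})$ in the model (\ref{weierstrass}). The transposition $(12)$ is an involution fixing the origin, so it acts as $-1$. In this way $S_3$ acts as $\Z/3\Z\rtimes\{\pm1\}$.

\begin{notation}\label{twist}
Let $\chi:\Gal(\overline k/k)\to\{\pm1\}$ be a character, and let $J_u$ be the twist of $E_u$ by $\chi$. The subgroup generated by $(0,0)$ becomes a subgroup of $J_u$, which we identify with the module $M$ attached to $\chi$. Set
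$$W_k(u)=\mathrm{Ker}\,[H^1(k,M)\to H^1(k,J_u)].$$
This is the image of the Kummer map of the isogeny $J_u\to J_u/M$. The kernel of the dual isogeny is $M^*$.
\end{notation}

A cocycle $\xi$ with values in $M$ defines a homomorphism $(\xi,\chi)$ from $\Gal(\overline k/k)$ to $\Z/3\Z\rtimes\{\pm1\}=S_3$, and so a cubic \'etale algebra $B_\xi$. Every cubic \'etale algebra whose discriminant has character $\chi$ arises in this way. The algebra $B_\xi$ is a field if and only if the corresponding affine action on $\Z/3\Z$ has no fixed point, that is, if and only if $\xi\neq0$ in $H^1(k,M)$.

The curve $C(B_\xi,u)$ is the twist of $E_u$ by $(\xi,\chi)$. It is thus a torsor under $J_u$, whose class is the image of $\xi$ up to sign. Consequently
\begin{equation}\label{points}
W_k(u)=\{\xi\in H^1(k,M)\mid C(B_\xi,u)(k)\neq\varnothing\}.
\end{equation}

\medskip
{\bf Local fields}

\begin{lemma}\label{norm}
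Suppose that $k$ is complete for a discrete valuation, that $B$ is a field, and that $C(B,u)$ has a $k$-point. Then $u$ is a norm from $B$, and $|u|\leqslant1$.
\end{lemma}

\begin{proof}
If $x\in B^\times$ represents the point, then $u=\N(\Tr(x)/x)$, and $|\Tr(x)|\leqslant|x|$.
\end{proof}

For $k=\Q_p$ we write $W_p(u)$ for $W_k(u)$. We abbreviate $H^1(\Q_p,M)$ and its unramified subgroup to $H^1$ and $H^1_{\nr}$.

\begin{prop}\label{local}
{\rm (1)} The group $W_p(u)$ is a locally constant function of $u\in\Q_p\setminus\{0,27\}$.

{\rm (2)} If $p\neq3$, if $\chi$ is unramified, and if $u$ and $u-27$ are units, then $W_p(u)=H^1_{\nr}$.

{\rm (3)} If $v_p(u)<0$, then $W_p(u)=0$.

{\rm (4)} If $u$ is close enough to $27$, then $W_p(u)=H^1$.

{\rm (5)} If $p\equiv1\pmod3$ and $\chi$ is nontrivial over $\Q_p$, then $H^1=0$.
\end{prop}

In case (5) the prime $p$ is called {\it silent} for $\chi$.

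\begin{proof}
The group $H^1$ is finite. For each $\xi$, the curves $C(B_\xi,u)$ with $u\neq0,27$ form a smooth and proper family. The set of $u$ for which there is a $\Q_p$-point is therefore open and closed, and (1) follows from (\ref{points}). In case (2) the curve $J_u$ has good reduction by (\ref{weierstrass}), and the Kummer image of an isogeny of degree prime to $p$ is then the unramified subgroup. Statement (3) follows from Lemma \ref{norm}. Statement (4) follows from Lemma \ref{smooth} (2) and the implicit function theorem. In case (5), neither $M$ nor $M^*$ has nonzero invariants, so $H^1=0$ by local duality and the Euler characteristic formula.
\end{proof}

If $\chi$ is trivial or equal to $\omega$, there are no silent primes. The next result will serve as a substitute.

\begin{prop}\label{local bis}
Let $p$ be an odd prime with $p\equiv2\pmod3$.

{\rm (1)} Let $\chi=1$. Then $H^1=H^1_{\nr}$ has dimension one. We have $W_p(u)=0$ if $v_p(u)=1$, and $W_p(u)=H^1$ if $v_p(u-27)=1$.

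{\rm (2)} Let $\chi=\omega$. Then $H^1$ has dimension one and $H^1_{\nr}=0$. We have $W_p(u)=H^1$ if $v_p(u)=1$ or $v_p(u-27)=1$.
\end{prop}

\begin{proof}
Every unit of $\Q_p$ is a cube. This gives the description of $H^1$, by class field theory in case (1) and by Kummer theory in case (2). Let $\xi\neq0$.

In case (1), the field $B_\xi$ is unramified. An element of valuation $1$ is not a norm from it, so Lemma \ref{norm} gives the first assertion. The second follows from Lemma \ref{smooth} (2) over $\mathbf F_p$ and Hensel's lemma.

In case (2), we have $B_\xi=\Q_p(\pi)$ with $\pi^3=p$. If $v_p(u-27)=1$, then $(27-u)/(pu)$ is a cube $b^3$, and $1+b\pi$ lies on $C(B_\xi,u)$. If $v_p(u)=1$, then $p^2u/(27-u)$ is a cube $a^3$, and $a+\pi^2$ lies on $C(B_\xi,u)$.
\end{proof}

\section{Selmer groups}\label{selmer}

In this section $k=\Q$, and $\chi$ is the character of $\Q(\sqrt d)$ for some $d\in\Q^\times$.

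\medskip
{\bf A criterion for rational points}

\medskip
Let $u\in\Q\setminus\{0,27\}$. By Proposition \ref{local} (2), the groups $W_p(u)$ form a Selmer structure $W(u)$. The group $\Sel(W(u))$ is the Selmer group of the isogeny $J_u\to J_u/M$. By Tate's local duality (\cite{Mi}, I, \S3), the group $\Sel^*(W(u))$ is the Selmer group of the dual isogeny.

\begin{prop}\label{criterion}
Suppose that the pair $(\dim\Sel(W(u)),\dim\Sel^*(W(u)))$ is equal to
$$(1,0)\ \text{ if }\chi\neq1,\omega,\qquad (1,1)\ \text{ if }\chi=1,\qquad (2,0)\ \text{ if }\chi=\omega.$$
If $\chi=1$, suppose also that $u$ is not a cube. Then $\Sel_{3^\infty}(J_u/\Q)$ has corank one. If the $3$-converse holds for $J_u$, then $C(B_\xi,u)(\Q)$ is infinite for all $\xi\in\Sel(W(u))$.
\end{prop}

\begin{proof}
Write $J=J_u$ and $W=W(u)$. The sequence $0\to M\to J[3]\to M^*\to0$ yields the exact sequence
$$0\to M(\Q)\to J(\Q)[3]\to M^*(\Q)\to\Sel(W)\to\Sel_3(J/\Q)\to\Sel^*(W).$$
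The last map is onto. This is clear if $\chi\neq1$. If $\chi=1$, the Kummer map $J(\Q)\to H^1(\Q,M^*)=\Q^\times/\Q^{\times3}$ of the dual isogeny factors through $\Sel_3(J/\Q)$. Up to inversion it is given by the function $y$ of (\ref{weierstrass}), which has a triple zero at $(0,0)$ and a triple pole at the origin. Its value $-u^{-1}$ at $(0,-u^{-1})$ is not a cube, and so generates $\Sel^*(W)$.

Counting orders, we find $|\Sel_3(J/\Q)|=3\,|J(\Q)[3]|$ in all three cases. This means that
$$\mathrm{rank}\,J(\Q)+\dim\Sha(J/\Q)[3]=1.$$
If the rank is one, then $\Sha(J/\Q)[3^\infty]=0$. If the rank is zero, then $\Sha(J/\Q)[3^\infty]$ is either $\Q_3/\Z_3$ or a nonzero finite cyclic group. The latter is impossible, since a finite $\Sha(J/\Q)[3^\infty]$ carries a nondegenerate alternating pairing \cite{Ca}. In both cases the corank is one.

If the $3$-converse holds, then the rank is one and $\Sha(J/\Q)[3]=0$. The torsor $C(B_\xi,u)$ is then trivial, and has infinitely many rational points.
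\end{proof}

{\bf Modifying a Selmer structure}

\medskip
Set $F_0=\Q(\sqrt{-3},\sqrt d)$. Let $F$ be a multiquadratic number field containing $F_0$, and let $\tau^+,\tau^-\in\Gal(F/F_0)$. Let $W$ be a Selmer structure on $M$. Let $S$ be a finite set of places containing $3$, the primes ramified in $F$, and the primes at which $W_p\neq H^1_{\nr}$.

\begin{prop}\label{modification}
Let $\xi$ be a nonzero element of $\Sel(W)$. There exist disjoint finite sets $P^+$ and $P^-$ of primes outside $S$, with Frobenius $\tau^+$ and $\tau^-$ respectively, having the following property. Define $W'$ by
$$W'_p=H^1\ \text{ for }p\in P^+,\qquad W'_p=0\ \text{ for }p\in P^-,\qquad W'_p=W_p\ \text{ otherwise}.$$

{\rm (1)} If $\chi\neq1,\omega$, then $\Sel(W')=\langle\xi\rangle$ and $\Sel^*(W')=0$.

{\rm (2)} If $\chi=1$, then $\Sel(W')=\langle\xi\rangle\oplus\langle\eta\rangle$ and $\Sel^*(W')=0$.

{\rm (3)} If $\chi=\omega$, then $\Sel(W')=\langle\xi\rangle$ and $\Sel^*(W')=\langle\eta\rangle$.

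\noindent
In {\rm (2)} and {\rm (3)}, $\eta$ is an element of $H^1(\Q,\Z/3\Z)$ that is ramified at some prime of $P^+\cup P^-$.
\end{prop}

The primes are supplied by the following lemma.

\begin{lemma}\label{chebotarev}
Let $M'$ be $M$ or $M^*$, let $\eta_1,\dots,\eta_r\in H^1(\Q,M')$ be linearly independent, and let $\tau\in\Gal(F/F_0)$. For every subset $T$ of $\{1,\dots,r\}$, there are infinitely many primes $p$ with Frobenius $\tau$ in $F$ such that $(\eta_j)_p=0$ if and only if $j\in T$.
\end{lemma}

\begin{proof}
As $[F_0:\Q]$ is prime to $3$, the $\eta_j$ restrict to linearly independent homomorphisms $\Gal(\overline\Q/F_0)\to M'$. These cut out an extension of $F_0$ with group $(\Z/3\Z)^r$. It is Galois over $\Q$, and linearly disjoint from $F$ over $F_0$. Hence some element of $\Gal(\overline\Q/F_0)$ restricts to $\tau$ and is killed by $\eta_j$ exactly when $j\in T$. Apply Chebotarev's theorem to this element.
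\end{proof}

\begin{proof}[Proof of Proposition \ref{modification}]
We start with empty sets and add one new prime at a time, choosing it by Lemma \ref{chebotarev}. We write $\Sel$ and $\Sel^*$ for the groups of the current structure. Each new prime splits in $F_0$, so that $\dim H^1=2$ and $\dim H^1_{\nr}=1$. By (\ref{GW}), the effect is as follows.
\begin{itemize}
\item Adding $p$ to $P^+$ raises $\delta$ by one, and replaces $\Sel^*$ by the subgroup of classes that vanish at $p$. The group $\Sel$ can only grow.
\item Adding $p$ to $P^-$ lowers $\delta$ by one, and replaces $\Sel$ by the subgroup of classes that vanish at $p$. This subgroup has codimension at most one.
\end{itemize}

As long as $\Sel^*\neq0$, add to $P^+$ a prime at which some element of $\Sel^*$ does not vanish. After finitely many steps $\Sel^*=0$, and we still have $\xi\in\Sel$.

Next, as long as $\Sel$ contains an element $\xi'\notin\langle\xi\rangle$, add to $P^-$ a prime $p$ with $\xi_p=0$ and $\xi'_p\neq0$. Both $\dim\Sel$ and $\delta$ drop by one, so $\Sel^*$ remains zero. We arrive at $\Sel=\langle\xi\rangle$ and $\Sel^*=0$, which proves (1).

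If $\chi=1$, add one more prime $p$ to $P^+$. Then $\Sel^*=0$ and $\dim\Sel=2$, and any $\eta\in\Sel$ outside $\langle\xi\rangle$ is ramified at $p$.

If $\chi=\omega$, add to $P^-$ one more prime $p$, with $\xi_p=0$. Then $\Sel$ is unchanged, so $\dim\Sel^*=1$. A generator $\eta$ is ramified at $p$, because $\Sel^*$ was zero before this step.
\end{proof}

\section{Fibre products and Brauer classes}\label{products}

Let $I=\{1,\dots,n\}$. For each $i\in I$, let $K_i$ be a cubic field of discriminant $d_i$, and let $g_i\in\mathrm{PGL}_2(\Q)$. Let $\chi_i$ be the character of $\Q(\sqrt{d_i})$, let $M_i$ be the corresponding module, and choose $\xi_i\in H^1(\Q,M_i)$ with $B_{\xi_i}\simeq K_i$. The class $\xi_i$ is nonzero, and it is unramified at the primes not dividing $d_i$. We call $i$ cyclic, pure or generic according to the type of $K_i$.

\begin{notation}
Set
$$a_i=g_i^{-1}(0),\qquad b_i=g_i^{-1}(27),\qquad c_i=g_i^{-1}(\infty),$$
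and $\Sigma_i=\{a_i,b_i,c_i\}$. Let $\Sigma\subset\PP^1(\Q)$ be the union of the $\Sigma_i$, and set $U=\PP^1\setminus\Sigma$. For $e\in\Sigma$, set $I_e=\{i\in I\mid e\in\Sigma_i\}$, and let $L_e$ be a primitive binary linear form over $\Z$ vanishing at $e$. There are constants $\kappa_i,\kappa'_i\in\Q^\times$ such that
\begin{equation}\label{forms}
g_i=\kappa_iL_{a_i}/L_{c_i},\qquad g_i-27=\kappa'_iL_{b_i}/L_{c_i}.
\end{equation}
Let $f:X^0\to U$ be the smooth projective family whose fibre at $t$ is
$$\prod_{i\in I}C(K_i,g_i(t)),$$
and let $X$ be a smooth projective compactification of $X^0$.
\end{notation}

\begin{remark}\label{geometry}
Resolving the base points of the $i$-th pencil gives a relatively minimal, geometrically rational elliptic surface over $\PP^1$. It is smooth above $\PP^1\setminus\Sigma_i$, and its relative canonical sheaf is the pull-back of $\mathcal O(1)$. If the $\Sigma_i$ are pairwise disjoint, the fibre product of these surfaces is smooth, and we may take it for $X$. Its canonical sheaf is the pull-back of $\mathcal O(n-2)$. For $n=2$ it is the Calabi--Yau threefold of the introduction (see \cite{Sch}). For $n\geqslant3$ it has Kodaira dimension one.
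\end{remark}

We allow the sets $\Sigma_i$ to meet, subject to the following condition.

\medskip\noindent
{\bf Condition (G).} For each $e\in\Sigma$ such that $I_e$ has at least two elements, one of the following holds.
\begin{itemize}
\item[(a)] The numbers $-3$ and $d_i$, for $i\in I_e$, are linearly independent in $\Q^\times/\Q^{\times2}$.
\item[(b)] We have $e=a_i$ for all $i\in I_e$, and some element of $\Gal(\overline\Q/\Q)$ fixes $\sqrt{-3}$ and sends $\sqrt{d_i}$ to $-\sqrt{d_i}$ for all $i\in I_e$.
\end{itemize}

\medskip
Condition (G) holds for arbitrary fields if the $\Sigma_i$ are pairwise disjoint. It holds for arbitrary $g_i$ if $-3,d_1,\dots,d_n$ are independent modulo squares. It implies that $I_e=\{i\}$ whenever $i$ is cyclic or pure and $e\in\Sigma_i$.

\medskip
{\bf Brauer classes}

\medskip
Let $I'$ be the set of cyclic indices, and set
$$\Lambda=\Big\{\lambda:I'\to\Z/3\Z\ \Big|\ \sum_{i\in I'}\lambda(i)\xi_i=0\Big\}.$$
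Let $z\in\Q(X)^2$ be a pair of homogeneous coordinates for $f$. For $\lambda\in\Lambda$, set
$$\cA_\lambda=\sum_{i\in I'}\lambda(i)\,(\xi_i,L_{c_i}(z))\in\Br(\Q(X)).$$
By the definition of $\Lambda$, this class does not change when $z$ is multiplied by a scalar.

\begin{prop}\label{unramified}
The classes $\cA_\lambda$ belong to $\Br(X)$.
\end{prop}

\begin{proof}
Let $\nu$ be the valuation attached to a prime divisor of $X$, and scale $z$ so that it is integral and primitive at $\nu$. Up to sign, the residue of $(\xi_i,L_{c_i}(z))$ is $\nu(L_{c_i}(z))$ times the restriction of $\xi_i$ to the residue field.

Suppose that $\nu(L_{c_i}(z))>0$. Then $L_{a_i}(z)$ is a unit, so $\nu(g_i\circ f)<0$. The curve $C(K_i,g_i\circ f)$ has a point over $\Q(X)$. By Lemma \ref{norm}, the field $K_i$ embeds in the completion of $\Q(X)$ at $\nu$, and hence in the residue field. The restriction of $\xi_i$ is therefore zero. All the residues vanish, and we conclude by purity.
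\end{proof}

\section{The Hasse principle}\label{hasse}

The notation is that of \S\ref{products}. For $t\in U(\Q)$, let $J_{i,t}$ be the Jacobian of $C(K_i,g_i(t))$. It is the twist of $E_{g_i(t)}$ by $\chi_i$. Our main result is

\begin{theo}\label{main}
Suppose that {\rm (G)} holds. Let $(x_v)\in\prod_vX^0(\Q_v)$ be such that
$$\sum_v\inv_v\,\cA_\lambda(x_v)=0\quad\text{for all }\lambda\in\Lambda.$$
Then there exists $t\in U(\Q)$, arbitrarily close to $f(x_v)$ for $v$ in any given finite set of places, such that the following hold for all $i\in I$.

{\rm (1)} The curve $C(K_i,g_i(t))$ has points everywhere locally, and $\Sel_{3^\infty}(J_{i,t}/\Q)$ has corank one.

{\rm (2)} If the $3$-converse holds for $J_{i,t}$, then $C(K_i,g_i(t))$ has infinitely many rational points.
\end{theo}

We first put Theorem \ref{GTZ} in the form in which it will be used; compare \cite{HSW}.

\begin{notation}
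Let $S_0$ be a finite set of places containing $\infty$, $2$, $3$ and the primes $p\leqslant|\Sigma|$. We take it large enough for the $d_i$, $\kappa_i$, $\kappa'_i$ and the determinants of all pairs of distinct forms $L_e$ to be units outside $S_0$.

Let $p\notin S_0$. Since $p+1>|\Sigma|$, there is a vector of $\Z_p^2$ at which all the $L_e$ are units. For each $e\in\Sigma$ and each $r\geqslant1$, there is also a vector at which $L_e$ has valuation $r$ and the other forms are units.

A {\it local datum} is a finite set $S\supset S_0$ of places, together with vectors $z_\infty\in\R^2$ and $z_p\in\Z_p^2$ for the primes $p\in S$, such that $L_e(z_v)\neq0$ for all $e\in\Sigma$ and $v\in S$. We denote by $t_v\in U(\Q_v)$ the point with coordinates $z_v$.
\end{notation}

\begin{lemma}\label{primes}
Given a local datum, there exists $z\in\Z^2$ with the following properties. It is arbitrarily close to $z_p$ for the primes $p\in S$, and $z/\|z\|$ is arbitrarily close to $z_\infty/\|z_\infty\|$. Moreover $L_e(z)=m_e\ell_e$ for all $e\in\Sigma$, where the $m_e$ are units outside $S$ and the $\ell_e$ are distinct primes outside $S$.
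\end{lemma}

\begin{proof}
Choose $z_0\in\Z^2$ very close to $z_p$ for the primes $p\in S$. Let $m_e$ be the integer having the sign of $L_e(z_\infty)$ and absolute value $\prod_{p\in S}p^{v_p(L_e(z_0))}$. Let $Q$ be a high power of the product of the primes of $S$, and set
$$\psi_e(Y)=L_e(z_0+QY)/m_e.$$
These polynomials have integer coefficients, and their values on $\Z^2$ are units at the primes of $S$. If $p\notin S$, then $z_0+QY$ runs through all vectors modulo $p$, so some value of $\prod\psi_e$ is prime to $p$.

The linear parts of the $\psi_e$ are pairwise non-proportional, and positive at $z_\infty$. Choose a narrow open convex cone $\Omega$ of directions close to that of $z_\infty$, such that the linear parts are positive and pairwise distinct on $\overline\Omega\setminus\{0\}$. Theorem \ref{GTZ} provides arbitrarily large $Y\in\Omega\cap\Z^2$ for which all the $\psi_e(Y)$ are prime. Take $z=z_0+QY$.
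\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $F=\Q(\sqrt{-3},\sqrt{d_1},\dots,\sqrt{d_n})$ and $G=\Gal(F/\Q)$. For each $e\in\Sigma$ we choose $\sigma_e\in G$ as follows. If $I_e=\{i\}$ with $i$ cyclic or pure, then $\sigma_e$ changes the sign of $\sqrt{-3}$. Otherwise, $\sigma_e$ fixes $\sqrt{-3}$ and changes the sign of $\sqrt{d_i}$ for all $i\in I_e$. For $i\in I$ and $e\in\{b_i,c_i\}$, we also choose $\tau_{i,e}\in G$ fixing $\sqrt{-3}$ and $\sqrt{d_i}$, and changing the sign of $\sqrt{d_j}$ for all $j\in I_e\setminus\{i\}$. These choices are possible by (G).

A local datum determines a Selmer structure $W^i$ on each $M_i$, namely
$$W^i_p=W_p(g_i(t_p))\ \text{ for }p\in S,\qquad W^i_p=H^1_{\nr}\ \text{ for }p\notin S.$$
For $e\in\Sigma$ and a character $\theta$ unramified outside $S$, it also determines
$$[\theta,e]=\sum_{v\in S}\inv_v(\theta,L_e(z_v))\in\Q/\Z.$$

We start with a set $S\supset S_0$ containing the places at which we wish to approximate, and such that $\cA_\lambda(x_v)=0$ for all $\lambda\in\Lambda$ and $v\notin S$. We choose the $z_v$ so that $t_v=f(x_v)$. By (\ref{points}) we have $\xi_i\in\Sel(W^i)$ for all $i$. The first four steps modify the datum. They preserve this property, and do not move the points $t_v$ already chosen.

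\medskip\noindent
{\it Step 1. We arrange that}
\begin{equation}\label{one}
[\xi_i,c_i]=0\quad\text{for all cyclic }i.
\end{equation}
The hypothesis on $(x_v)$ says that $\sum_{i\in I'}\lambda(i)[\xi_i,c_i]=0$ for all $\lambda\in\Lambda$. Thus $\xi_i\mapsto-[\xi_i,c_i]$ extends to a linear form on the span of the $\xi_i$, $i\in I'$. By Chebotarev's theorem there is a prime $q\notin S$ with $\xi_i(\Fr_q)=-[\xi_i,c_i]$ for all $i\in I'$. Add $q$ to $S$, and take $z_q=qy$, where all the $L_e(y)$ are units. Then (\ref{one}) holds. The $W^i$ are unchanged, by (\ref{forms}) and Proposition \ref{local} (2).

\medskip\noindent
{\it Step 2. We arrange that}
\begin{equation}\label{two}
[\theta,e]=\theta(\sigma_e)\quad\text{for all }e\in\Sigma\text{ and }\theta\in\mathrm{Hom}(G,\Q/\Z).
\end{equation}
We treat the points $e$ one after the other. There is an element $\rho\in G$ such that $\theta(\rho)=\theta(\sigma_e)-[\theta,e]$ for all $\theta$. Lift it to an element of $2$-power order in the Galois group of the normal closure of $FK_1\cdots K_n$, and let $q\notin S$ be a prime with this Frobenius. Add $q$ to $S$, choosing $z_q$ so that $L_e(z_q)$ has valuation one and the other forms are units. This corrects $[\theta,e]$, and has no effect at the other points of $\Sigma$.

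None of the algebras $K_i\otimes\Q_q$ is a field, so all the $\xi_i$ vanish at $q$. Hence we still have $\xi_i\in\Sel(W^i)$, and (\ref{one}) is preserved.

\medskip\noindent
{\it Step 3. We arrange that each $W^i$ satisfies the conclusion of Proposition \ref{modification} for the class $\xi_i$.}

For $i=1,\dots,n$ in turn, apply that proposition to $W^i$ and the current set $S$, with $\tau^+=\tau_{i,b_i}$ and $\tau^-=\tau_{i,c_i}$. Add the resulting sets $P_i^+$ and $P_i^-$ to $S$. Set $e=b_i$ if $p\in P_i^+$, and $e=c_i$ if $p\in P_i^-$. Choose $z_p$ so that $v_p(L_e(z_p))$ is a large multiple of $6$ and the other forms are units. By Proposition \ref{local} (4) and (3), the group $W^i_p$ becomes $H^1$ in the first case and $0$ in the second, as required.

The structures $W^j$ with $j\neq i$ do not change. Indeed, if $j\notin I_e$, then $W^j_p=H^1_{\nr}$ by Proposition \ref{local} (2). If $j\in I_e$, then $p$ is silent for $\chi_j$. Conditions (\ref{one}) and (\ref{two}) are preserved as well. The characters involved are unramified at $p$ and killed by $6$, and all the forms have valuation divisible by $6$ at $z_p$.

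For $i$ cyclic or pure, let $\eta_i$ be the character provided by Proposition \ref{modification}, and let $p_i\in P_i^+\cup P_i^-$ be a prime at which it is ramified. The character $\eta_i$ is unramified outside $S$, and also at the primes of $P_j^+\cup P_j^-$ for $j\neq i$.

\medskip\noindent
{\it Step 4. We arrange that}
\begin{equation}\label{three}
[\eta_i,c_i]\neq0\ \text{ for all cyclic }i,\qquad [\eta_i,b_i]\neq0\ \text{ for all pure }i.
\end{equation}
If the condition fails for $i$, multiply $z_{p_i}$ by a unit $\varepsilon$ such that $\inv_{p_i}(\eta_i,\varepsilon)\neq0$. The point $t_{p_i}$ does not move. The other characters occurring in (\ref{one}), (\ref{two}) and (\ref{three}) are unramified at $p_i$, so the other conditions are unaffected.

\medskip\noindent
{\it Step 5. The choice of $t$.}

Apply Lemma \ref{primes}, and let $t\in U(\Q)$ be the point with coordinates $z$. We take the approximation close enough for two purposes. First, $W_p(g_i(t))=W^i_p$ for all $i\in I$ and all primes $p\in S$; this is possible by Proposition \ref{local} (1). Second, $L_e(z)/L_e(z_v)$ is a sixth power in $\Q_v$ for all $e\in\Sigma$ and $v\in S$. The reciprocity law for $(\theta,L_e(z))$ then gives
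\begin{equation}\label{frobenius}
\theta(\Fr_{\ell_e})=-[\theta,e]
\end{equation}
for every character $\theta$ that is killed by $6$ and unramified outside $S$. In particular, by (\ref{two}), the prime $\ell_e$ has Frobenius $\sigma_e$ in $F$.

Fix $i\in I$ and set $u=g_i(t)$. Write $\ell_a,\ell_b,\ell_c$ for the primes attached to $a_i,b_i,c_i$. By (\ref{forms}),
$$v_{\ell_a}(u)=1,\qquad v_{\ell_b}(u-27)=1,\qquad v_{\ell_c}(u)=-1,$$
and $u$ and $u-27$ are units at all other primes outside $S$. Hence the Selmer structures $W(u)$ and $W^i$ on $M_i$ can differ only at $\ell_a$, $\ell_b$ and $\ell_c$. We distinguish three cases.

\smallskip
Suppose that $i$ is generic. The three primes are silent for $\chi_i$, so $W(u)=W^i$. Thus $\Sel(W(u))=\langle\xi_i\rangle$ and $\Sel^*(W(u))=0$.

\smallskip
Suppose that $i$ is cyclic. The three primes are odd and congruent to $2$ modulo $3$. By Propositions \ref{local} (3) and \ref{local bis} (1), we obtain $W(u)$ from $W^i$ by replacing a group of dimension one by $0$ at $\ell_a$ and at $\ell_c$. As $\delta(W^i)=2$, formula (\ref{GW}) gives $\delta(W(u))=0$.

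By (\ref{one}), (\ref{three}) and (\ref{frobenius}), the class $\xi_i$ vanishes at $\ell_c$ and $\eta_i$ does not. Now consider $(\xi_i,u)\in\Br(\Q)$. It vanishes at the real place. It vanishes at the primes of $S$ by Lemma \ref{norm}, since $C(K_i,u)$ has points there. It also vanishes at $\ell_c$, and at the primes outside $S$ where $u$ is a unit. By reciprocity it vanishes at $\ell_a$, which means that $\xi_i$ vanishes at $\ell_a$. Therefore $\Sel(W(u))=\langle\xi_i\rangle$ and $\dim\Sel^*(W(u))=1$. Note also that $u$ is not a cube.

\smallskip
Suppose that $i$ is pure. The three primes are again odd and congruent to $2$ modulo $3$. By Propositions \ref{local} (3) and \ref{local bis} (2), we obtain $W(u)$ from $W^i$ by replacing $0$ by $H^1$, of dimension one, at $\ell_a$ and at $\ell_b$. Hence $\xi_i\in\Sel(W(u))$, and $\delta(W(u))=\delta(W^i)+2=2$. The elements of $\Sel^*(W(u))$ are multiples of $\eta_i$ that vanish at $\ell_b$. By (\ref{three}) and (\ref{frobenius}) we get $\Sel^*(W(u))=0$, and so $\dim\Sel(W(u))=2$.

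\smallskip
In each case $\xi_i\in\Sel(W(u))$, so that $C(K_i,u)$ has points everywhere locally, and the hypotheses of Proposition \ref{criterion} are satisfied. That proposition gives the remaining assertions.
\end{proof}

The first two theorems of the introduction are the case $n=2$, $g_1=\mathrm{id}$, $g_2=g$ of the following corollaries.

\begin{coro}\label{conditional}
Suppose that {\rm (G)} holds, and that the $3$-converse holds for all elliptic curves over $\Q$. If $X$ has an adelic point orthogonal to the classes $\cA_\lambda$, then $X(\Q)$ is Zariski dense in $X$. In particular, the Hasse principle holds for $X$ when $\Lambda=0$.
\end{coro}

\begin{proof}
The set $X^0(\Q_v)$ is dense in $X(\Q_v)$, and the evaluation of the $\cA_\lambda$ is locally constant. We may therefore assume that the adelic point $(x_v)$ lies in $\prod_vX^0(\Q_v)$. Every real fibre of $f$ has a real point, and the $\cA_\lambda$ vanish at real points, so $f(x_\infty)$ can be chosen freely in $U(\R)$. Theorem \ref{main} then gives infinitely many $t\in U(\Q)$ for which each of the curves $C(K_i,g_i(t))$ has infinitely many rational points. The Zariski closure of $X(\Q)$ contains the corresponding fibres, and so is equal to $X$.
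\end{proof}

For $n=2$, the group $\Lambda$ is nonzero only if $K_1$ and $K_2$ are isomorphic cyclic fields.

\begin{coro}\label{unconditional}
Suppose that {\rm (G)} holds, that $d_i\equiv2\pmod3$ for all $i\in I$, and that there exists $t_3\in\PP^1(\Q_3)$ such that all the $g_i(t_3)$ are units. If $X$ has points everywhere locally, then $X(\Q)$ is Zariski dense in $X$.
\end{coro}

\begin{proof}
The characters $\chi_i$ are unramified and nontrivial at $3$. Hence all the $K_i$ are generic, and $\Lambda=0$. Moreover $K_i\otimes\Q_3$ is not a field, because the Frobenius at $3$ acts as a transposition. The point $t_3$ lies in $U$, and by (\ref{points}) the fibre above it has a $\Q_3$-point. We take this point for $x_3$.

If $t$ is close to $t_3$, then $g_i(t)$ and $g_i(t)-27$ are $3$-adic units. By (\ref{weierstrass}), the curve $J_{i,t}$ has good reduction at $3$. It contains $M_i$, so the $3$-converse holds for it by Theorem \ref{converse}. We now argue as in the preceding proof, including $3$ among the places at which we approximate.
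\end{proof}

The classes $\cA_\lambda$ cannot be omitted from Corollary \ref{conditional}.

\begin{example}\label{counterexample}
Let $K_1=K_2=K$ be the cubic subfield of $\Q(\zeta_7)$, with $\xi_1=\xi_2=\xi$, and set
$$g_1(t)=(t-2)/7,\qquad g_2(t)=2+1/t.$$
Then $\Sigma_1=\{2,191,\infty\}$ and $\Sigma_2=\{-1/2,1/25,0\}$, so we may take for $X$ a Calabi--Yau threefold.

The variety $X$ has points everywhere locally. This is clear at the real place and at the primes that split in $K$. If $p$ is inert and $u$ is a $p$-adic unit, then $C(K,u)$ has a $\Q_p$-point, because its reduction has a smooth rational point. Indeed, a smooth cubic over $\mathbf F_p$ has a rational point. In the singular case we use Lemma \ref{smooth} (2) if $p>2$, and an element of $\mathbf F_8\setminus\{1\}$ of trace $1$ if $p=2$. By Proposition \ref{local} (4), we can therefore take $t$ close to $191$ for the inert primes at which $g_2(191)=383/191$ is a unit. For $p=191$ and $p=383$ we take $t=1$.

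For $p=7$, write $K\otimes\Q_7=\Q_7(\pi)$, where $\pi^3=\varpi$ is a uniformizer of $\Q_7$. The elements $1+\pi+c\pi^2$ with $c\in\Z_7$ have trace $3$, and their norms $1+\varpi(1-3c+\varpi c^3)$ fill $1+7\Z_7$. As $383/191\equiv27\pmod7$, we can again take $t$ close to $191$.

On the other hand, $(\xi,t)$ is one of the classes $\cA_\lambda$. If $p$ does not split in $K$, then $g_1(t)$ and $g_2(t)$ are integral at every point of $X^0(\Q_p)$, by Lemma \ref{norm}. If $p$ is inert, it follows that $t$ is a unit, and the local invariant is zero. If $p=7$, then $t\equiv2\pmod7$. Since $2$ is not a cube modulo $7$, the local invariant is nonzero. It is zero at all other places. By continuity the same holds on $X(\Q_v)$, and so $X(\Q)=\varnothing$.
\end{example}

\section{An application to cubic threefolds}\label{application}

Let $K$ and $K'$ be cubic fields. Let $\alpha,\beta\in\Q^\times$ and $\gamma\in\Q$ be such that $27\gamma\notin\{0,\alpha,\beta,\alpha+\beta\}$. The triples $(x,y,w)\in K\times K'\times\Q$ with $\Tr(x)=\Tr(y)=w$ form a vector space of dimension $5$. In the corresponding $\PP^4$, let $V$ be the hypersurface
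$$\alpha\,\N(x)+\beta\,\N(y)=\gamma w^3.$$

The threefold $V$ is smooth. Its section by $w=0$ is smooth, being defined by the sum of two separable binary cubic forms in distinct variables. On the plane $\Tr=1$, the critical values of the norm lie in $\{0,1/27\}$ by Lemma \ref{smooth}. The condition on $\gamma$ thus excludes singular points with $w\neq0$.

\begin{theo}\label{cubic}
Suppose that one of the following holds.

{\rm (1)} The discriminants of $K$ and $K'$ are congruent to $2$ modulo $3$, and $\alpha,\beta,\gamma$ are integers with $3\nmid\alpha\beta$.

{\rm (2)} The fields $K$ and $K'$ are generic, and the $3$-converse holds for all elliptic curves over $\Q$.

\noindent
Then the Hasse principle holds for $V$.
\end{theo}

\begin{proof}
Take $n=2$, $K_1=K$, $K_2=K'$, and
$$g_1(t)=\alpha/t,\qquad g_2(t)=\beta/(\gamma-t).$$
Setting $t=\alpha\,\N(x)/w^3$ defines a birational map from $V$ to $X^0$. Its inverse is obtained by scaling $x$ and $y$ to have trace $1$. As $V$ is smooth, $X^0$ has points everywhere locally if $V$ does. It suffices to show that $X(\Q)$ is then Zariski dense.

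We have $\Sigma_1=\{\infty,\alpha/27,0\}$ and $\Sigma_2=\{\infty,\gamma-\beta/27,\gamma\}$. Their only common point is $a_1=a_2=\infty$. Under either hypothesis both fields are generic, so $\chi_1$ and $\chi_2$ are nontrivial on $\Gal(\overline\Q/\Q(\sqrt{-3}))$. A group is not the union of two proper subgroups, hence this group has an element at which both characters take the value $-1$. Thus (G) holds, by (b), and $\Lambda=0$.

In case (2) we apply Corollary \ref{conditional}. In case (1), choose $t_3\in\{1,2\}$ with $t_3\not\equiv\gamma\pmod3$. Then $g_1(t_3)$ and $g_2(t_3)$ are $3$-adic units, and we apply Corollary \ref{unconditional}.
\end{proof}

\end{document}
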